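\documentclass[]{article}

\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ii}{^{-1}}
\newcommand{\con}{\leftrightarrow}
\newcommand{\ncon}{\nleftrightarrow}
\DeclareMathOperator{\Cay}{Cay}

\title{Cayley graphs with infinitely many infinite clusters at the uniqueness threshold}
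\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that every non-amenable group with $p_u<1$ has a Cayley graph on which Bernoulli bond percolation has infinitely many infinite clusters at the uniqueness threshold $p_u$.
Applied to surface groups, this shows that the number of infinite clusters at $p_u$ depends on the generating set, which answers a question recorded by Hutchcroft and Pan. The connectedness of the free minimal spanning forest depends on the generating set as well.
For one-ended hyperbolic groups, we show that every large enough ball is a suitable generating set.
\end{abstract}

\section{Introduction}

The systematic study of percolation on Cayley graphs was initiated by Benjamini-Schramm~\cite{BS96} in 1996.
One phenomenon that Euclidean lattices do not display is a second phase transition, at which infinitely many infinite clusters merge into one.

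\begin{definition}[Benjamini-Schramm \cite{BS96}]
In \textbf{Bernoulli percolation} of parameter $p$ on a graph $X$, the edges are independently open with probability $p$ and closed otherwise.
We write $\bbP_p$ for its law.
The components of the open subgraph are the \textbf{clusters}, and $x\con y$ means that $x$ and $y$ lie in the same cluster.

The \textbf{uniqueness threshold} of $X$ is
$$p_u(X)=\inf\{p \mid \text{there is $\bbP_p$-a.s.\ exactly one infinite cluster}\}.$$
\end{definition}

Our groups are finitely generated. Generating sets are finite, symmetric and do not contain the identity, and Cayley graphs have no multiple edges.
On a Cayley graph, the number of infinite clusters is a.s.\ constant and equal to $0$, $1$ or $\infty$~\cite{NS81}, and it equals $1$ for all $p>p_u$~\cite{HP99}.
The condition $p_u<1$ does not depend on the generating set~\cite{LS99}, and it holds for all one-ended finitely presented groups~\cite{BB99}.

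The number of infinite clusters at $p_u$ itself is known in few cases.
It is $1$ on planar non-amenable one-ended Cayley graphs, by Benjamini-Schramm~\cite{BS01}.
Uniqueness at $p_u$ fails on the product of a tree and a line (Schonmann~\cite{Sch99}), on non-amenable products (Peres~\cite{Per00}, Gaboriau-Tucker-Drob~\cite{GTD16}), on Kazhdan groups (Lyons-Schramm~\cite{LS99}), and on groups with an amenable $wq$-normal subgroup of exponential growth (Hutchcroft-Pan~\cite{HP24}).
More is known below $p_u$. Every non-amenable group has a Cayley graph with an interval of parameters giving infinitely many infinite clusters~\cite{PSN00,Thom15}, and a recent preprint~\cite{OAI26} obtains such an interval on all non-amenable quasi-transitive graphs.
The planar case shows that this interval need not contain $p_u$.

Hutchcroft-Pan~\cite[Section 1]{HP24} point out that it is unknown whether the number of infinite clusters at $p_u$ depends on the generating set.
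We show that it does.

\begin{theoremA}\label{thm: main}
Let $G$ be a non-amenable group with $p_u<1$.
Then $G$ has a Cayley graph $Y$ on which percolation of parameter $p_u(Y)$ has a.s.\ infinitely many infinite clusters.
\end{theoremA}

The assumption $p_u<1$ is necessary, as there is a single cluster at $p=1$.

The proof occupies Section~\ref{section: A}.
Its strategy has a parallel in the work of Lazarovich-Le Coz~\cite{LLC} on separation profiles.
To show that a surface amalgam is hard to cut, they find an annulus in which a supposedly small cut reduces to a few distant walls. The attached sheets then provide more paths across one wall than the cut can block.
Here the cut is the interface between clusters, and long generators play the role of the sheets.
Uniqueness at $p_u$ would make the interface sparse for some $p<p_u$.
A spectral estimate shows that a long edge crossing a sparse interface rarely meets it again far away.
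Some open edge would then join the two sides of any infinite wall, which is absurd.
So all walls are finite, and from this we deduce uniqueness at $p$, a contradiction.

\begin{corollary}\label{cor: surface}
The fundamental group of a closed orientable surface of genus $g\ge2$ has two Cayley graphs, both with $p_u<1$, such that at their respective uniqueness thresholds the first has a unique infinite cluster and the second has infinitely many.
\end{corollary}

\begin{proof}
The standard Cayley graph is planar, non-amenable and one-ended.
By~\cite{BS01} it has $p_u<1$ and a unique infinite cluster at $p_u$.
Theorem~\ref{thm: main} gives the second graph.
\end{proof}

In particular, uniqueness at $p_u$ is not a quasi-isometry invariant.
It is observed in~\cite{HP24} that, in the non-amenable examples understood so far, uniqueness at $p_u$ coincides with positivity of the first $\ell^2$-Betti number.
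For a surface group this number is $2g-2$, so the coincidence is not a general rule.

Give the edges of a graph independent uniform labels in $[0,1]$, and delete each edge that carries the largest label of some cycle.
What remains is the \textbf{free minimal spanning forest}.
Pete-Tim\'ar~\cite{PT22} proved that connectedness of the free \emph{uniform} spanning forest depends on the generating set, and we obtain the analogue for the minimal one.

\begin{corollary}
The free minimal spanning forest is a.s.\ connected on the first graph of Corollary~\ref{cor: surface}, and a.s.\ disconnected on the second.
\end{corollary}

\begin{proof}
The forest is a.s.\ connected on every planar non-amenable one-ended Cayley graph~\cite[Section 5]{LPS06}.
For the second graph we repeat an argument from the same paper.
Take $x,y$ in distinct infinite components of the subgraph of labels at most $p_u$.
If the forest contains a path from $x$ to $y$, its largest label $u$ exceeds $p_u$.
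By uniqueness at a rational $p\in(p_u,u)$, there is also a path from $x$ to $y$ with labels at most $p$.
So $u$ is the largest label of a cycle, a contradiction.
\end{proof}

For hyperbolic groups, the generating set requires no special choice.

\begin{theoremA}\label{thm: balls}
Let $G$ be a one-ended hyperbolic group with a word metric, and let $S_n$ be the set of non-trivial elements of length at most $n$.
For all large enough $n$, percolation on $\Cay(G,S_n)$ has a.s.\ infinitely many infinite clusters at its uniqueness threshold.
\end{theoremA}

This leaves open how often the planar behaviour can occur.

\begin{question}
Which one-ended hyperbolic groups have at least one Cayley graph with a unique infinite cluster at $p_u$?
\end{question}

Our proof uses the independence of the many edges at a vertex, and does not apply to site percolation.

\begin{question}
For site percolation, does the number of infinite clusters at $p_u$ depend on the generating set?
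\end{question}

\section{Proof of Theorem~\ref{thm: main}}\label{section: A}

Let $G$ be a non-amenable group with identity $o$, and let $X=\Cay(G,A)$ satisfy $p_u(X)<1$.
Distances are always measured in $X$.
Put $\bar A=A\cup\{o\}$ and $a=|\bar A|$, so that a ball of radius $n$ has at most $a^n$ points.
For a word $w$ in the alphabet $\bar A$, let $w_i\in G$ be the product of its first $i$ letters.

For a finitely supported $\nu\colon G\to[0,\infty)$, let $\|\nu\|$ be the operator norm on $\ell^2(G)$ of the matrix $\nu(x\ii y)$.
It is monotone in $\nu$ and at least $\max\nu$.
Invariance and equivariance refer to the left action of $G$.
We shall often use \textbf{mass transport}: $\sum_y f(o,y)=\sum_x f(x,o)$ for every diagonally invariant $f\ge0$.

\begin{definition}\label{def: spread}
A sequence $(S_n)$ of finite symmetric subsets of $G-\{o\}$ is \textbf{spread out} if there is $c>0$ such that, for all large $n$:
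\begin{enumerate}[label=(\roman*)]
\item $|S_n\cap sS_n|\ge c|S_n|>0$ for every $s\in A$;
\item there is a probability measure $\pi$ on words $w\in\bar A^n$ under which $w_n$ is uniform on $S_n$, and under which the law $\nu_{ij}$ of $w_i\ii w_j$ satisfies
$$\|\nu_{ij}\|\le n^2e^{-c(j-i)}\qquad\text{for } 0\le i<j\le n.$$
\end{enumerate}
\end{definition}

By (i), each $s\in A$ is a product of two elements of $S_n$, so $S_n$ generates $G$.

\begin{fact}\label{fact: existence}
There is a spread out sequence in $G$.
\end{fact}

\begin{proof}
Following Thom~\cite{Thom15}, we use a level set of a convolution power.
Let $\mu$ be uniform on $\bar A$. By Kesten's criterion, $\rho=\|\mu\|<1$.
The non-zero values of $\mu^{n-2}$ lie in $[a^{-(n-2)},1]$.
Hence one of the symmetric sets
$$T=\{g \mid a^{-l-1}<\mu^{n-2}(g)\le a^{-l}\},\qquad 0\le l\le n-2,$$
has $\mu^{n-2}(T)\ge1/n$.
Then $\mu^{n-2}\ge 1/(an|T|)$ on $T$, and $|T|\ge\rho^{-(n-2)}/n$ tends to infinity.

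Let $S_n=\bar AT\bar A-\{o\}$.
We have $|T|/2\le|S_n|\le a^2|T|$ and $S_n\cap sS_n\supseteq T-\{o,s\}$, which gives (i).
Moreover $\mu^n\ge1/(2a^3n|S_n|)$ on $S_n$.
To define $\pi$, choose a uniform $g\in S_n$ and then a uniform word of length $n$ with product $g$.
Such a word has probability $a^{-n}/(|S_n|\mu^n(g))\le 2a^3n\cdot a^{-n}$.
Thus $\nu_{ij}\le2a^3n\,\mu^{j-i}$, which gives (ii).
\end{proof}

We shall prove the following statement.

\begin{proposition}\label{prop: main}
If $(S_n)$ is spread out and $n$ is large enough, then percolation on $\Cay(G,S_n)$ has a.s.\ infinitely many infinite clusters at its uniqueness threshold.
\end{proposition}

From now on $S=S_n$, $d=|S|$, $Y=\Cay(G,S)$ and $p_u=p_u(Y)$.
By (ii), the endpoints of an edge of $Y$ are at distance at most $n$, and $\|\one_S\|\le dn^2e^{-cn}$.
We consider percolation on $Y$ with a parameter $p\in[p_u/2,1)$, and we define $D$ by
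$$1-p=e^{-2D/d}.$$
Throughout, $n$ is assumed large. Neither the meaning of ``large'' nor the constants in $O(\cdot)$ depend on $p$, and these constants do not depend on $n$.

\begin{fact}\label{fact: D large}
We have $D\ge e^{cn/2}$.
\end{fact}

\begin{proof}
Counting paths, $\bbP_q(o\con x)\le\sum_m q^m\one_S^{*m}(x)$.
If $q\|\one_S\|<1$, this function of $x$ is in $\ell^2(G)$.
On the other hand, a unique infinite cluster would make $\bbP_q(o\con x)$ bounded away from $0$, by the Harris inequality.
So $p_u\ge1/\|\one_S\|$, and $D\ge pd/2\ge e^{cn}/(4n^2)$.
\end{proof}

\begin{definition}
Join two points of $G$ when they are at distance at most $n$.
The terms \textbf{$n$-connected} and \textbf{$n$-component} refer to this graph.

The \textbf{interface} of a percolation configuration on $Y$ is
$$I=\{x\in G \mid x\ncon xs \text{ for some } s\in A\}.$$
Its $n$-components are called \textbf{walls}.
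\end{definition}

\begin{fact}\label{fact: counting}
Let $\kappa=ea^n$ and let $U_0\subset G$ be finite and non-empty.
There are at most $\kappa^m$ sets $U\supseteq U_0$ of size $m$ all of whose $n$-components meet $U_0$.
\end{fact}

\begin{proof}
Explore $U$ from $U_0$ by a fixed breadth-first rule.
This makes at most $ma^n$ tests, and $U$ is determined by which of them discover a new point.
There are at most $\sum_{k\le m}\binom{ma^n}{k}\le(ea^n)^m$ possibilities.
\end{proof}

The next fact says that many edges of $Y$ cross a wall near each of its points.

\begin{fact}\label{fact: crossing}
Let $k(x)=|\{y\in xS \mid x\ncon y\}|$. For every $x\in I$,
$$\sum_{x'\in x\bar A\cap I}k(x')\ge cd.$$
\end{fact}

\begin{proof}
Take $s\in A$ with $x\ncon xs$, so that $xs\in I$.
Each point of $x(S\cap sS)$ is adjacent in $Y$ to both $x$ and $xs$, and lies in the cluster of at most one of them.
\end{proof}

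The main step is the following lemma.

\begin{lemma}\label{lem: sparse to finite}
If $\bbP_p(o\in I)\le n^{-3}$, then a.s.\ all walls are finite.
\end{lemma}

Its proof needs two general facts.
The first says that a set with infinite $n$-components cannot concentrate on rare events, however sparse it is.

\begin{fact}\label{fact: animals}
Let $J\subseteq G$ and $V\colon G\to[0,\infty)$ be random, with an invariant joint law.
Assume that all $n$-components of $J$ are infinite, and that $\bbE\exp\big(\sum_{x\in U}V(x)\big)\le e^{2|U|}$ for every finite $U\subset G$.
Let $K=3+\log\kappa=O(n)$. Then
$$\bbE[V(o);\,o\in J]\le K\,\bbP(o\in J).$$
In particular, let $(N(x))_{x\in G}$ be independent Poisson variables of mean $\lambda$, jointly invariant with $J$. If $\Lambda\ge\max(\lambda,1)$, then
\begin{equation}\label{eq: poisson}
\bbE\big[|N(o)-\lambda|;\,o\in J\big]\le K\sqrt\Lambda\;\bbP(o\in J).
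\end{equation}
\end{fact}

\begin{proof}
By Fact~\ref{fact: counting} and Markov's inequality, the probability that $V$ has average greater than $K$ on some finite $n$-connected set containing $o$ and of size at least $m_0$ is at most
$\sum_{m\ge m_0}\kappa^me^{(2-K)m}\le2e^{-m_0}$.

Mark the points of $J$ independently with probability $\epsilon$, and give them independent uniform labels.
Assign each point of $J$ to the nearest marked point for the graph metric of its $n$-component, breaking ties by the smallest label.
This partitions $J$ into cells.
A cell contains a geodesic from each of its points to its marked point, so it is $n$-connected.
It has a single marked point, so it is a.s.\ finite by mass transport.
As the $n$-components are infinite, the probability that $o$ lies in a cell of size less than $m_0$ tends to $0$ with $\epsilon$.

Let $V_H=\min(V,H)$.
By mass transport, $\bbE[V_H(o);o\in J]$ is unchanged if $V_H(o)$ is replaced by the average of $V_H$ on the cell of $o$.
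Letting $\epsilon\to0$, we get
$$\bbE[V_H(o);\,o\in J]\le K\,\bbP(o\in J)+2He^{-m_0}.$$
Now let $m_0\to\infty$, and then $H\to\infty$.

For \eqref{eq: poisson}, take $V=u|N-\lambda|$ with $u=\Lambda^{-1/2}\le1$.
We have $\bbE e^{\pm u(N-\lambda)}\le e^{\lambda u^2}\le e$, so $\bbE e^{V(x)}\le2e\le e^2$.
\end{proof}

The second fact is a conditional form of the spectral gap for factors of i.i.d.\ processes, see for instance Lyons-Nazarov~\cite{LN11}.

\begin{fact}\label{fact: spectral}
Let $\xi=(\xi_z)_{z\in G}$ and $\zeta=(\zeta_z)_{z\in G}$ be two independent i.i.d.\ families.
Let $\psi\colon G\to\bbR$ be a bounded equivariant function of $(\xi,\zeta)$ with $\bbE[\psi(o)\mid\zeta]=0$.
Let $M\colon G\times G\to[0,\infty)$ be a bounded equivariant function of $\zeta$ which vanishes on pairs at distance more than $n$.
Assume that a.s.\ $\sum_{x,y}M(x,y)h(x)h(y)\le\sigma\|h\|_2^2$ for all $h\ge0$. Then
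$$\sum_y\bbE[M(o,y)\psi(o)\psi(y)]\le\sigma\,\bbE[\psi(o)^2].$$
\end{fact}

\begin{proof}
For fixed $\zeta$, let $\psi(x)=\sum_U\psi_U(x)$ be the Hoeffding decomposition with respect to $\xi$.
Here $U$ ranges over the finite non-empty subsets of $G$, and terms indexed by different sets are orthogonal.
Put
$$f_U(x)=\bbE[\psi_U(x)^2\mid\zeta]^{1/2},\qquad h_z(x)=\Big(\sum_{U\ni z}\frac{f_U(x)^2}{|U|}\Big)^{1/2}.$$
Then $\sum_zh_z(o)^2=\bbE[\psi(o)^2\mid\zeta]$. Using the Cauchy-Schwarz inequality twice,
$$\bbE[\psi(o)\psi(y)\mid\zeta]\le\sum_z\sum_{U\ni z}\frac{f_U(o)f_U(y)}{|U|}\le\sum_zh_z(o)h_z(y).$$
So the quantity to be bounded is at most $\sum_{y,z}\bbE[M(o,y)h_z(o)h_z(y)]$.
Translating each term by $z\ii$, this equals
$$\bbE\sum_{x,y}M(x,y)h_o(x)h_o(y)\le\sigma\,\bbE\sum_xh_o(x)^2=\sigma\,\bbE\sum_zh_z(o)^2,$$
as required.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem: sparse to finite}]
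Let $J$ be the union of the infinite walls and $\eta=\bbP_p(o\in J)$.
We know that $\eta\le n^{-3}$, and we must show that $\eta=0$.

We first realise the percolation by paths of $X$.
For $x\in G$ and $w\in\bar A^n$, let $\Pi(x,w)$ be independent Poisson variables of mean $D\pi(w)$.
We view $\Pi(x,w)$ as a number of copies of the path $(xw_0,\dots,xw_n)$.
Declare an edge of $Y$ open when some path of $\Pi$ goes from one of its endpoints to the other.
These paths have total intensity $2D/d$, so the open edges have law $\bbP_p$.

The first claim says that a path rarely meets $J$ at two distant times.
The difficulty is that $J$ depends on $\Pi$.
We deal with it by conditioning on a small part of $\Pi$, in the spirit of the strong ergodicity theorem of Chifan-Ioana~\cite{CI10}.

\begin{claim}\label{claim: far}
If $0\le i<j\le n$ and $j-i\ge\sqrt n$, then both
$$\sum_wD\pi(w)\,\bbP(w_i,w_j\in J)\quad\text{and}\quad\sum_w\bbE[\Pi(o,w);\,w_i,w_j\in J]$$
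are $O(n^{-3}D\eta)$.
\end{claim}

\begin{proof}
Write $\phi=\one_J$ and $\nu=\nu_{ij}$, so that $\|\nu\|\le n^2e^{-c\sqrt n}\le n^{-6}/8$.
The first sum equals $D\sum_y\nu(y)\bbE[\phi(o)\phi(y)]$.
By Fact~\ref{fact: spectral} with $\psi=\phi-\eta$ and trivial $\zeta$, it is at most $D(\eta^2+\|\nu\|\eta)$, as required.

For the second sum, write $\Pi=\Pi_1+\dots+\Pi_{n^3}$, where the $\Pi_r$ are independent Poisson processes of the same intensity. Put
$$\Delta=n^{-3}D,\qquad b=n^{-6}\Delta.$$
By Fact~\ref{fact: D large}, both are exponentially large in $n$.
Let $M_r(x,y)$ be the number of paths of $\Pi_r$ which are at $x$ at time $i$ and at $y$ at time $j$.
These are independent Poisson variables of mean $\Delta\nu(x\ii y)$.
By invariance, the second sum equals
\begin{equation}\label{eq: colours}
\sum_r\sum_y\bbE[M_r(o,y)\phi(o)\phi(y)].
\end{equation}

Fix $r$, and consider the multigraph on $G$ with $M_r(x,y)$ edges from $x$ to $y$.
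The out-degrees are independent Poisson variables of mean $\Delta$, and so are the in-degrees.
Let $\deg$ denote the total degree, in which loops count twice.
Call a finite set \emph{dense} if it spans a subgraph of minimal degree at least $b$, and let $Z$ be the union of all dense sets.

If a finite non-empty set $U_0$ lies in $Z$, then it lies in a dense set $U$ all of whose $n$-components meet $U_0$.
A given set $U$ of size $m$ spans a Poisson number of edges, of mean at most $\Delta\|\nu\|m\le bm/8$.
To be dense it must span at least $bm/2$ edges, which has probability at most
$\exp((e-1)bm/8-bm/2)\le e^{-bm/4}$.
By Fact~\ref{fact: counting},
$$\bbP(U_0\subseteq Z)\le\sum_{m\ge|U_0|}(\kappa e^{-b/4})^m\le e^{-n^5|U_0|}.$$
It follows that $\bbE\prod_{x\in U}(1+e^{n^5}\one_Z(x))\le2^{|U|}$ for every finite $U$.
So Fact~\ref{fact: animals} applies to $V=n^5\one_Z$, and gives $\bbP(o\in J\cap Z)\le Kn^{-5}\eta$.

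Let $Z'=Z\cup\{\deg>4\Delta\}$, and let $M_r'$ be obtained from $M_r$ by deleting all edges with an endpoint in $Z'$.
By mass transport and \eqref{eq: poisson}, the deleted edges contribute to the $r$-th term of \eqref{eq: colours} at most
\begin{align}\label{eq: deleted}
\bbE[\deg(o);\,o\in J\cap Z']
&\le2\,\bbE\big[|\deg(o)-2\Delta|;\,o\in J\big]+4\Delta\,\bbP(o\in J\cap Z)\\
&\le4K\sqrt\Delta\,\eta+4Kn^{-5}\Delta\eta=O(n^{-3}\Delta\eta).\notag
\end{align}

No non-empty finite subset of $G-Z'$ is dense.
In such a subset we can therefore repeatedly remove a vertex of degree less than $b$, reorienting its remaining edges away from it.
Each vertex is then the tail of at most $b$ edges and the head of at most $4\Delta$.
By the Cauchy-Schwarz inequality,
\begin{equation}\label{eq: norm}
\sum_{x,y}M'_r(x,y)h(x)h(y)\le\sqrt{4b\Delta}\,\|h\|_2^2=2n^{-3}\Delta\|h\|_2^2
\end{equation}
for all finitely supported $h\ge0$, and hence for all $h\ge0$.

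Let $\phi_r=\bbE[\phi\mid\Pi_r]$ and $\psi_r=\phi-\phi_r$.
Since $M_r'$ is a function of $\Pi_r$, the mixed terms vanish in the following expansion:
\begin{align}\label{eq: kept}
\sum_y\bbE[M'_r(o,y)\phi(o)\phi(y)]
&=\sum_y\bbE\big[M'_r(o,y)\big(\psi_r(o)\psi_r(y)+\phi_r(o)\phi_r(y)\big)\big]\\
&\le2n^{-3}\Delta\eta+2\Delta\,\bbE[\phi_r(o)^2].\notag
\end{align}
For the first term we used \eqref{eq: norm} and Fact~\ref{fact: spectral}, where $\zeta_z$ records the paths of $\Pi_r$ starting at $z$ and $\xi_z$ records the other paths starting at $z$.
For the second we used $2\phi_r(o)\phi_r(y)\le\phi_r(o)^2+\phi_r(y)^2$, mass transport and the degree bound.

Finally, the variables $\phi_r(o)-\eta$ are the projections of $\phi(o)-\eta$ on mutually orthogonal subspaces, because the $\Pi_r$ are independent. Hence
$$\sum_r\bbE[\phi_r(o)^2]\le n^3\eta^2+\eta\le2\eta.$$
Summing \eqref{eq: deleted} and \eqref{eq: kept} over the $n^3$ values of $r$, we see that \eqref{eq: colours} is $O(\Delta\eta)=O(n^{-3}D\eta)$.
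\end{proof}

We now compare the paths of $\Pi$ that cross $J$ with the number predicted by the intensity.
As in the sparsification of graphs by random sampling~\cite{SS11}, we express this comparison through a quadratic form.

Take a Hilbert space with an orthonormal basis indexed by the clusters, and let $u(x)$ be the basis vector of the cluster of $x$.
For $y\in x\bar A$, put
$$\nabla(x,y)=\one_J(x)\,\big(u(y)-u(x)\big).$$
This vector has norm at most $\sqrt2$.
For $w\in\bar A^n$ and $0\le i<n$, let $\nabla_i(w)=\nabla(w_i,w_{i+1})$, and set
$$F(w)=\Big\|\sum_{i}\nabla_i(w)\Big\|^2.$$
If the path $(w_0,\dots,w_n)$ avoids $J$, then $F(w)=0$.
If it meets $J$, then all of its points in $I$ lie in $J$, since they are at distance at most $n$ from $J$.
As $u(w_{i+1})=u(w_i)$ whenever $w_i\notin I$, the sum then telescopes to $u(w_n)-u(o)$.

In both cases $F(w)=0$ when $o\con w_n$, so $\Pi(o,w)F(w)=0$.
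On the other hand, $F(w)=2$ when $o\in J$ and $o\ncon w_n$.
By Fact~\ref{fact: crossing} and invariance, $a\,\bbE[k(o);o\in J]\ge cd\eta$. Therefore
\begin{equation}\label{eq: lower}
\sum_w\bbE\big[(D\pi(w)-\Pi(o,w))F(w)\big]\ge\frac{2D}{d}\,\bbE[k(o);\,o\in J]\ge\frac{2c}{a}D\eta.
\end{equation}
The left-hand side is the sum of the $n^2$ terms
$$t_{ij}=\sum_w\bbE\big[(D\pi(w)-\Pi(o,w))\,\langle\nabla_i(w),\nabla_j(w)\rangle\big],\qquad0\le i,j<n.$$

\begin{claim}\label{claim: terms}
We have $|t_{ij}|=O(n^{-3}D\eta)$, uniformly in $i$ and $j$.
\end{claim}

\begin{proof}
By symmetry we may assume that $l=j-i\ge0$.
The scalar product is at most $2$ in absolute value, and it vanishes unless $w_i,w_j\in J$.
So Claim~\ref{claim: far} covers the case $l\ge\sqrt n$.

Let $l<\sqrt n$.
For $v\in\bar A^{l+1}$, let $N_v(x)$ be the number of paths of $\Pi$ which are at $x$ at time $i$ and whose next $l+1$ letters spell $v$.
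For fixed $v$, these are independent Poisson variables with a common mean $\lambda_v\le D$.
Translating the term indexed by $w$ by $w_i\ii$, we get
$$t_{ij}=\sum_v\bbE\big[(\lambda_v-N_v(o))\,\langle\nabla(o,v_1),\nabla(v_l,v_{l+1})\rangle\big].$$
By \eqref{eq: poisson}, $|t_{ij}|\le2a^{\sqrt n+1}K\sqrt D\,\eta$.
This is $O(n^{-3}D\eta)$ by Fact~\ref{fact: D large}.
\end{proof}

By \eqref{eq: lower} and Claim~\ref{claim: terms}, $(2c/a)D\eta=O(n\ii D\eta)$.
For large $n$ this forces $\eta=0$, and Lemma~\ref{lem: sparse to finite} is proved.
\end{proof}

The assumption $p_u(X)<1$ has not been used so far. It serves to get around finite walls.

\begin{lemma}\label{lem: finite to unique}
If $\bbP_p$-a.s.\ all walls are finite, then there is $\bbP_p$-a.s.\ a unique infinite cluster.
\end{lemma}

\begin{proof}
To a finite wall $U$ we associate the set $E$ of edges $\{x,y\}$ of $Y$ with $x\in U$ and $x\ncon y$.
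All these edges are closed.
Distinct walls are at distance more than $n$, so their sets $E$ are disjoint.
Call \emph{patch} any pair $(U,E)$ that arises in this way from some configuration.

\begin{claim}\label{claim: patches}
For a given $U$ there are at most $a^{n|U|}$ patches $(U,E)$, and each of them satisfies $(1-p)^{|E|}\le e^{-cD|U|/a}$.
\end{claim}

\begin{proof}
Summing Fact~\ref{fact: crossing} over $U$ gives $a\sum_{x\in U}k(x)\ge cd|U|$.
So $|E|\ge cd|U|/(2a)$, which is the second assertion.

For $x\in U$ and $y\in xS$, fix a path of $X$ of length at most $n$ from $x$ to $y$, and let $x'$ be its last point in $U$.
If $U$ is a wall, then no later point of the path is in $I$, so $x'\con y$.
Thus $E$ is determined by knowing which pairs of points of $U$ at distance at most $n$ lie in the same cluster.
These pairs are the edges of a graph on $U$, and they can be recovered from its components.
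In turn, the components can be recovered from the parent map of a rooted spanning forest, in which roots are fixed.
There are at most $a^{n|U|}$ such maps.
\end{proof}

Fix $p_0\in(1/2,1)$ with $p_0>p_u(X)$, and let $\bbP^X_{p_0}$ denote percolation on $X$.

\begin{claim}\label{claim: comparison}
For all $x\ne y$ in $G$, we have $\bbP_p(x\con y)\ge\bbP^X_{p_0}(x\con y)$.
\end{claim}

\begin{proof}
Let $X'$ be a finite subgraph of $X$ containing $x$ and $y$.
Say that a patch $(U,E)$ \emph{covers} the edges of $X'$ with an endpoint in $U$. There are at most $a|U|$ of them.
If $x\ncon y$ in $Y$, then every path of $X'$ from $x$ to $y$ meets $I$.
So, almost surely, the following event $\mathcal S$ holds whenever $x\ncon y$: there is a finite family of patches, with pairwise disjoint and entirely closed sets $E$, whose covered edges separate $x$ from $y$ in $X'$.
By monotone convergence, it suffices to bound $\bbP_p(\mathcal S)$ when only a finite list of patches is allowed.

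We first make the patches independent, by the splitting argument of van den Berg-Kesten~\cite{BK85}.
Take the edges $e$ of $Y$ used in the list one at a time, and replace the state of $e$ by independent copies, one for each patch that uses it.
Condition on all other variables.
A family as in $\mathcal S$ uses at most one copy of $e$.
So either $\mathcal S$ is already decided, or it holds exactly when one of a certain non-empty set of copies is closed.
Hence the replacement does not decrease the probability of $\mathcal S$.
We conclude that $\bbP_p(\mathcal S)$ is at most the probability that the covered edges separate $x$ from $y$, when each patch is present independently with probability $(1-p)^{|E|}$.

Next we trade the patches for closed edges of $X'$, as in the interpolation of~\cite{DGRSY20}.
Let $q=(1-p_0)/2$.
Remove from $X'$ the covered edges, and in addition close each edge independently with probability $q$.
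This only increases the probability of separation.
Now discard the patches one at a time. When discarding $(U,E)$, raise the closing probability of each edge it covers by
$$\delta=(1-p)^{|E|}q^{-a|U|}.$$
By Fact~\ref{fact: counting} and Claim~\ref{claim: patches}, the total increase at any edge is at most
$$2\sum_{m\ge1}\big(\kappa a^ne^{-cD/a}q^{-a}\big)^m,$$
which is less than $q$ by Fact~\ref{fact: D large}.
So the closing probabilities stay in $[q,2q]\subseteq[q,1-q]$.

Let us check that such a step does not decrease the probability of separation.
Condition on everything except the presence of $(U,E)$ and the states of the edges it covers.
In the absence of the patch, separation is then an increasing function of the set of closed edges among those it covers.
If this function is constant, nothing changes.
Otherwise, discarding the patch loses at most $(1-p)^{|E|}$.
But some covered edge is then pivotal in some configuration of the covered edges, so it is pivotal with probability at least $q^{a|U|}$.
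By Russo's formula, raising the closing probabilities gains at least $\delta q^{a|U|}=(1-p)^{|E|}$.

At the end no patch is left, and all closing probabilities are at most $1-p_0$.
So $\bbP_p(x\ncon y)\le\bbP^X_{p_0}(x\ncon y\text{ in }X')$.
The claim follows by letting $X'$ exhaust $X$.
\end{proof}

Since $\bbP^X_{p_0}$ has a unique infinite cluster, Claim~\ref{claim: comparison} and the Harris inequality give $\inf_{x,y}\bbP_p(x\con y)>0$.
By Lyons-Schramm~\cite[Theorem 4.1]{LS99}, Bernoulli percolation on a Cayley graph with this property has a.s.\ a unique infinite cluster.
This proves Lemma~\ref{lem: finite to unique}.
\end{proof}

It remains to put the two lemmas together.

\begin{proof}[Proof of Proposition \ref{prop: main} and Theorem \ref{thm: main}]
A finite set of size $m$ has at least $(d-\|\one_S\|)m\ge dm/2$ boundary edges in $Y$, and clusters are $n$-connected.
So, for $p=p_u/2$, the cluster of $o$ is finite with probability at most
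$$\sum_{m\ge1}\kappa^me^{-Dm}<n^{-3}/a.$$
By monotonicity, the same bound holds at $p_u$.

Suppose that there is a.s.\ at most one infinite cluster at $p_u$.
If $o\in I$, then some point of $\bar A$ has a finite cluster.
Hence $\bbP_{p_u}(o\in I)<n^{-3}$.
The event $\{o\notin I\}$ is an increasing union of events depending on finitely many edges, so its probability is lower semicontinuous in the parameter.
Thus $\bbP_p(o\in I)<n^{-3}$ for some $p\in[p_u/2,p_u)$.
By Lemmas~\ref{lem: sparse to finite} and~\ref{lem: finite to unique}, there is a.s.\ a unique infinite cluster at $p$.
This contradicts the definition of $p_u$.

The number of infinite clusters at $p_u$ is therefore neither $0$ nor $1$, so it is infinite.
This proves Proposition~\ref{prop: main}, and Theorem~\ref{thm: main} follows by Fact~\ref{fact: existence}.
\end{proof}

\section{Proof of Theorem~\ref{thm: balls}}\label{section: B}

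Let $G$ be a one-ended hyperbolic group with generating set $A$, and let $B_m$ be the ball of radius $m$ about $o$.
We use two classical properties of non-elementary hyperbolic groups.

\begin{proposition}[Coornaert \cite{Coo93}; Jolissaint \cite{Jol90}, de la Harpe \cite{dlH88}]\label{prop: classical}
There are constants $C,\alpha>0$ such that, for every $m\ge0$:
\begin{enumerate}[label=(\roman*)]
\item $C\ii e^{\alpha m}\le|B_m|\le Ce^{\alpha m}$;
\item $\|\nu\|\le C(1+m)^C\|\nu\|_2$ for every $\nu$ supported in $B_m$.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop: balls spread}
The sequence $S_n=B_n-\{o\}$ is spread out.
\end{proposition}

We first explain why this suffices.

\begin{proof}[Proof of Theorem \ref{thm: balls}]
The group $G$ is non-amenable.
It is finitely presented and one-ended, so it has $p_u<1$ by Babson-Benjamini~\cite{BB99}.
Propositions~\ref{prop: main} and~\ref{prop: balls spread} now give the result.
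\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: balls spread}]
For $s\in A$ we have $S_n\cap sS_n\supseteq B_{n-1}-\{o,s\}$.
Since $|B_n|\le a|B_{n-1}|$, condition (i) of Definition~\ref{def: spread} holds.

For each $g\in S_n$ choose one word of $\bar A^n$ with product $g$, and let $\pi$ be uniform on the chosen words.
Let $0\le i<j\le n$ and $m=j-i$.
Once $w_i\ii w_j$ is fixed, a chosen word $w$ is determined by $w_i\in B_i$ and $w_j\ii w_n\in B_{n-j}$. Hence
$$\|\nu_{ij}\|_2^2\le\max\nu_{ij}\le\frac{|B_i|\,|B_{n-j}|}{|S_n|}\le2C^3e^{-\alpha m}.$$
As $\nu_{ij}$ is supported in $B_m$, Proposition~\ref{prop: classical}(ii) gives $\|\nu_{ij}\|=O(e^{-\alpha m/4})$.
So condition (ii) holds for large $n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB99} E.~Babson and I.~Benjamini. Cut sets and normed cohomology with applications to percolation. \emph{Proc. Amer. Math. Soc.} 127 (1999).

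\bibitem{BS96} I.~Benjamini and O.~Schramm. Percolation beyond $\mathbb Z^d$, many questions and a few answers. \emph{Electron. Comm. Probab.} 1 (1996).

\bibitem{BS01} I.~Benjamini and O.~Schramm. Percolation in the hyperbolic plane. \emph{J. Amer. Math. Soc.} 14 (2001).

\bibitem{BK85} J.~van den Berg and H.~Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985).

\bibitem{CI10} I.~Chifan and A.~Ioana. Ergodic subequivalence relations induced by a Bernoulli action. \emph{Geom. Funct. Anal.} 20 (2010).

\bibitem{Coo93} M.~Coornaert. Mesures de Patterson-Sullivan sur le bord d'un espace hyperbolique au sens de Gromov. \emph{Pacific J. Math.} 159 (1993).

\bibitem{DGRSY20} H.~Duminil-Copin, S.~Goswami, A.~Raoufi, F.~Severo and A.~Yadin. Existence of phase transition for percolation using the Gaussian free field. \emph{Duke Math. J.} 169 (2020).

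\bibitem{GTD16} D.~Gaboriau and R.~Tucker-Drob. Approximations of standard equivalence relations and Bernoulli percolation at $p_u$. \emph{C. R. Math. Acad. Sci. Paris} 354 (2016).

\bibitem{HP99} O.~H\"aggstr\"om and Y.~Peres. Monotonicity of uniqueness for percolation on Cayley graphs: all infinite clusters are born simultaneously. \emph{Probab. Theory Related Fields} 113 (1999).

\bibitem{dlH88} P.~de la Harpe. Groupes hyperboliques, alg\`ebres d'op\'erateurs et un th\'eor\`eme de Jolissaint. \emph{C. R. Acad. Sci. Paris S\'er. I} 307 (1988).

\bibitem{HP24} T.~Hutchcroft and M.~Pan. Percolation at the uniqueness threshold via subgroup relativization. arXiv:2409.12283.

\bibitem{Jol90} P.~Jolissaint. Rapidly decreasing functions in reduced $C^*$-algebras of groups. \emph{Trans. Amer. Math. Soc.} 317 (1990).

\bibitem{LLC} N.~Lazarovich and C.~Le Coz. Hyperbolic groups with logarithmic separation profile. arXiv:2110.13595.

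\bibitem{LN11} R.~Lyons and F.~Nazarov. Perfect matchings as IID factors on non-amenable groups. \emph{European J. Combin.} 32 (2011).

\bibitem{LPS06} R.~Lyons, Y.~Peres and O.~Schramm. Minimal spanning forests. \emph{Ann. Probab.} 34 (2006).

\bibitem{LS99} R.~Lyons and O.~Schramm. Indistinguishability of percolation clusters. \emph{Ann. Probab.} 27 (1999).

\bibitem{NS81} C.~M. Newman and L.~S. Schulman. Infinite clusters in percolation models. \emph{J. Statist. Phys.} 26 (1981).

\bibitem{OAI26} OpenAI. Nonuniqueness of percolation on nonamenable quasi-transitive graphs. Preprint, github.com/openai/math, 2026.

\bibitem{PSN00} I.~Pak and T.~Smirnova-Nagnibeda. On non-uniqueness of percolation on nonamenable Cayley graphs. \emph{C. R. Acad. Sci. Paris S\'er. I} 330 (2000).

\bibitem{Per00} Y.~Peres. Percolation on nonamenable products at the uniqueness threshold. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 36 (2000).

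\bibitem{PT22} G.~Pete and \'A.~Tim\'ar. The free uniform spanning forest is disconnected in some virtually free groups. \emph{Ann. Probab.} 50 (2022).

\bibitem{Sch99} R.~H. Schonmann. Percolation in $\infty+1$ dimensions at the uniqueness threshold. In \emph{Perplexing Problems in Probability}, Birkh\"auser, 1999.

\bibitem{SS11} D.~A. Spielman and N.~Srivastava. Graph sparsification by effective resistances. \emph{SIAM J. Comput.} 40 (2011).

\bibitem{Thom15} A.~Thom. A remark about the spectral radius. \emph{Int. Math. Res. Not.} (2015).

\end{thebibliography}

\end{document}
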